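\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\KL}{\mathrm{KL}}

\title[Nearly Minimal Influence for Every Function]{A Cut-and-Freeze Protocol with\\ Nearly Minimal Influence for Every Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Several players evaluate a function of their random inputs over a public channel, and some of them cheat with unlimited computing power. We show that, for any fixed number of players, one efficient protocol holds the cheaters to within a polylogarithmic factor of the least possible influence, for every function at once. This proves a conjecture of Goldreich, Goldwasser and Linial, who settled the case of two players. We also attain the optimal exponent $1-t/m$ for collective sampling by $m$ players of whom $t$ cheat, with a loss that does not grow with $m$.
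\end{abstract}

\maketitle

\section{Introduction}

Suppose that three players each hold a random $n$-bit string and want to know whether the strings sum to zero. If they announce the strings in order, the last speaker can make the answer ``yes'' every time, although it should be ``yes'' with probability $2^{-n}$. Cryptography would let the players commit to their strings first. In the \emph{full-information model} of Ben-Or and Linial \cite{BL} there is no such remedy: all messages are public, and cheaters have unlimited computing power.

Most work in this model concerns flipping a coin or electing a leader \cite{BL,Saks,AN,RZ,Feige}. In 1991, Goldreich, Goldwasser and Linial \cite{GGL} asked how well an arbitrary function can be evaluated. For two players they determined the unavoidable influence of a cheater up to a polylogarithmic factor, and matched it with one generic protocol. They conjectured that the natural extension of this protocol remains nearly optimal beyond two players, whatever the function. To our knowledge, this has remained open even for three players of whom one cheats.

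We prove the conjecture for every fixed number of players and every coalition size, and we identify the parameter of the function that governs the answer. We also close the gap in the exponent that \cite{GGL} left for collective sampling.

Our starting point is the I-cut-you-freeze protocol, which Pegden, Procaccia and Yu \cite{PPY} designed for political districting. They show that neither party can pack a target population into one district, by following the density of the target in the unfrozen territory. A cut that shares the target evenly gives the chooser no way to raise this density. Any other turn raises it by at most the factor by which the territory shrinks, and because the parties alternate, these factors multiply to about the square root of the number of districts. We apply the same two observations to sets of possible inputs. The main new point is that every target splits into a few parts on which this accounting is nearly tight against \emph{all} protocols.

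\section{Setting and results}

There are $m\ge2$ players, and player $i$ holds an input $x_i\in\bits^n$. The inputs are independent and uniform. We write $\Omega=(\bits^n)^m$, and $\mu(A)$ for the density of a set $A$. Logarithms are to base 2.

A \emph{protocol} is a finite tree of histories. At each nonfinal history a prescribed player broadcasts a message, and the final history determines the output. A missing or malformed message is read as a default one. An honest player's messages depend on her input, her private coins and the history. The other players form a \emph{coalition}, fixed before the run, and follow an arbitrary joint strategy based on the history. A protocol \emph{with public coins} may also have a trusted referee broadcast fresh random bits.

A protocol \emph{computes} $f$ if it outputs $f(x)$ whenever all players are honest. A coalition that wants the output $v$ is aiming at the \emph{target} $T=f^{-1}(v)$, and a protocol for $f$ in particular decides whether $x\in T$.

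\begin{definition}
Let $T\subseteq\Omega$ be nonempty and let $1\le t<m$. If $\Pi$ decides whether $x\in T$, its \emph{influence} $\Inf_t(\Pi,T)$ is the largest probability with which a coalition of at most $t$ players can make the answer ``yes''. We let $\opt_t(T)$ be the infimum of $\Inf_t(\Pi,T)$ over all such protocols, with public coins allowed.
\end{definition}

Thus $\opt_t(T)\ge\mu(T)$, and the benchmark protocol may be tailored to both $T$ and $t$. By contrast, call a protocol \emph{generic} if it computes the identity map on $\Omega$. A generic protocol computes every $f$, since the players can apply $f$ to its output. We consider four generic protocols, and then sampling.

\subsection{Everyone announces}
If the players simply state their inputs in order, the last one can force the target $x_1\oplus\dots\oplus x_m=0$.

\subsection{Bit by bit}
The players could instead reveal their bits according to a fixed schedule. This fails already for $m=2$. One player owns some $s\ge n/2$ of the last $n$ bits in the schedule, and then the other owns $s$ of the first $n$. Let $T$ require these two $s$-bit strings to agree. The later player can force $T$. Yet $\opt_1(T)\le2^{-\lfloor s/2\rfloor}$, as one sees by comparing the strings one position at a time and alternating who speaks first.

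\subsection{Random bisections}
The protocol of \cite{GGL} replaces the schedule by random cuts. Each player has a \emph{residual set}, initially $\bits^n$. There are $n$ rounds, which we number from $n$ down to $1$, so that residual sets have size $2^j$ at the start of round $j$. In each round:
\begin{enumerate}
\item Public coins cut each residual set into two equal halves, uniformly and independently.
\item Each player in turn \emph{freezes} the half that does not contain her input. The other half becomes her residual set.
\end{enumerate}
The output is the $m$-tuple of surviving strings.

For $m=2$, it is shown in \cite{GGL} that the optimal influence is $\max\{\sqrt{\mu(T)},q\}$ up to a factor polylogarithmic in $1/\mu(T)$, where $q$ is the largest density of $T$ in a row or column. As observed there, these parameters do not suffice for three players. The targets $x_1\oplus x_2\oplus x_3=0$ and $x_1\oplus x_2=0$ both have density $2^{-n}$, even after any one input is fixed. But one cheater can reach the first with probability about $2^{-2n/3}$, and the second with probability about $2^{-n/2}$. The conjecture is that random bisections are nearly optimal nonetheless.

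\subsection{We-cut-you-freeze}
This protocol is the same, except that it has no referee. In step (1) of round $j$, the players jointly select the $m$ cuts, one after another, by the procedure of Lemma \ref{l.cut} with $r=1$ and $w=3mj$. It runs in time polynomial in $m$ and $n$.

Our main result covers both versions. Throughout, $C$ denotes a sufficiently large absolute constant.

\begin{theorem}\label{t.main}
Let $\Pi$ be the random-bisection protocol or the we-cut-you-freeze protocol. For all $n$, all $1\le t<m$ and all nonempty $T\subseteq\Omega$,
\[
\Inf_t(\Pi,T)\le\Bigl(m\log\frac2{\opt_t(T)}\Bigr)^{Ct}\,\opt_t(T).
\]
\end{theorem}

For fixed $m$, the loss is polylogarithmic in $1/\mu(T)$ and independent of $n$, as in the two-player theorem. No honest majority is needed. For growing $m$, the influence is $\opt_t(T)^{1-o(1)}$ whenever $\log(1/\opt_t(T))$ grows faster than $t\log m$.

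We can also say what the optimum is. For $A\subseteq\Omega$ and $S\subseteq[m]$, let
\[
q_A(x,S)=\Pr_{y\in\Omega}\bigl[y\in A\bigm| y_i=x_i\text{ for all }i\in S\bigr],
\]
and define
\begin{equation}\label{e.sigma}
\sigma_t(T)=\max_{\emptyset\ne A\subseteq T}\ \min_{x\in A}\ \min_{K\in\{1,2,4,\dots\}}\ \max_{S\subseteq[m]}\ K^{t-|S|}\,q_A(x,S).
\end{equation}
The term $S=\emptyset$ shows that the minimum over $K$ is attained and positive. Taking $K=1$ shows that $\sigma_t(T)\le1$.

\begin{theorem}\label{t.formula}
With $\sigma=\sigma_t(T)$, we have
\[
\frac{\sigma}{4(6m^2)^t}\le\opt_t(T)\le\Bigl(m\log\frac2\sigma\Bigr)^{Ct}\sigma.
\]
\end{theorem}

For example, take the target $x_1\oplus\dots\oplus x_r=0$, with $t<r\le m$ and $r$ dividing $n$. The outer maximum is attained at $A=T$, and $\sigma_t=\min_K\max\{K^t2^{-n},K^{t-r}\}=2^{-n(1-t/r)}$. This explains both three-player examples above.

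The exponential dependence on $t$ in Theorem \ref{t.main} cannot be avoided by any generic protocol.

\begin{theorem}\label{t.exp}
There is an absolute constant $\delta>0$ with the following property. Let $n=2$, let $m$ be even, and let $1\le t\le m/2$. For every generic protocol $\Pi$, even with public coins, some target $T$ of density $2^{-m}$ has $\Inf_t(\Pi,T)\ge2^{\delta t}\opt_t(T)$.
\end{theorem}

\subsection{Sampling}
In \emph{collective sampling} there are no inputs and no public coins, and honest players must produce a uniform element of $\bits^n$. For every such protocol and every set of density $\mu$, some $t$ players can land in the set with probability at least $\mu^{1-t/m}$ \cite{GGL}. The many-player protocol of \cite{GGL} has exponent $1-O(t/m)$, which gives no guarantee once $t/m$ exceeds a certain constant. Sanghvi and Vadhan \cite{SV} studied the number of rounds needed by two players. Gradwohl, Vadhan and Zuckerman \cite{GVZ} handled dishonest majorities, with nearly optimal tradeoffs for a density specified in advance.

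We obtain the exact exponent for all densities and all coalitions simultaneously, with a loss that does not grow with $m$. Here we follow \cite{PPY} more literally: the players cut into many pieces and freeze one piece per turn.

\begin{theorem}\label{t.sample}
For all $m$ and $n$ there is a sampling protocol, running in time polynomial in $m$ and $n$, with the following property. For every set $T\subseteq\bits^n$ of density $\mu>0$ and every coalition of $t<m$ players, the output lies in $T$ with probability at most
\[
C\Bigl(\log\frac2\mu\Bigr)^{Ct/m}\mu^{1-t/m}.
\]
\end{theorem}

\begin{remark}
Several of our tools are borrowed. The two-player analysis in \cite{GGL} already separates an early phase of balanced cuts from an endgame. The attack in Section \ref{s.lower} is the standard biased-continuation strategy; see \cite{HO}. Bounds on all the densities $q_A(x,S)$ are familiar from the work of Kim and Vu \cite{KV}, and the peeling in Lemma \ref{l.peel} imitates the degeneracy ordering of a graph. Lemma \ref{l.avoid} combines the random shifts of \cite{SV} with samplers, as used in \cite{GVZ}. The committees of Section \ref{s.sample} are elected by Feige's lightest-bin rule \cite{Feige}.
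\end{remark}

\section{What no protocol can prevent}\label{s.lower}

In this section we prove the lower bound of Theorem \ref{t.formula}, and then Theorem \ref{t.exp}.

Fix a protocol $\Pi$ that decides $T$. Append a last stage in which every player announces her input, leaving the output as it was. This does not change the influence, and each final history $\tau$ now names a point $x(\tau)\in\Omega$. Let $U(\pi)$ be the probability of reaching the history $\pi$ when everyone is honest.

We use the usual product structure of protocols. Given a history, the inputs and private coins of different honest players are independent, and their conditional laws do not depend on the coalition's strategy. In particular, if $U(\pi)>0$, an honest speaker at $\pi$ sends the message $a$ with probability $U(\pi a)/U(\pi)$.

Fix a nonempty $A\subseteq\Omega$, and put $p=\mu(A)$. Let $Z(\pi)$ be the probability that $x\in A$ in an honest run, given $\pi$. Let $P$ be the law of the final history of an honest run conditioned on $x\in A$. For $\tau$ in the support of $P$, set
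\[
W_i(\tau)=\prod\frac{Z(\pi a)}{Z(\pi)},\qquad W_S=\prod_{i\in S}W_i,
\]
where the first product runs over the steps $\pi\to\pi a$ of $\tau$ at which player $i$ speaks. Public coins do not change $Z$. Hence, on the support of $P$,
\begin{equation}\label{e.product}
W_{[m]}=1/p\qquad\text{and}\qquad P=U\cdot W_{[m]}.
\end{equation}
A player \emph{tilts} if she sends $a$ at $\pi$ with probability $\frac{U(\pi a)Z(\pi a)}{U(\pi)Z(\pi)}$ whenever $P$ can reach $\pi$. Elsewhere she plays arbitrarily.

\begin{lemma}\label{l.tilt}
If the players in $B$ tilt and the others are honest, then each $\tau$ in the support of $P$ occurs with probability $U(\tau)W_B(\tau)$. Consequently:
\begin{enumerate}
\item If $A\subseteq T$ and $|B|\le t$, then $\Inf_t(\Pi,T)\ge p\,\E_P[W_B]$.
\item For every $S\subseteq[m]$, we have $\E_P\bigl[q_A(x(\tau),S)/W_S\bigr]\le p$.
\end{enumerate}
\end{lemma}

\begin{proof}
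The first assertion follows by multiplying the probabilities of the steps of $\tau$. For (1), every $\tau$ in the support of $P$ has the answer ``yes'' and satisfies $U(\tau)=pP(\tau)$.

For (2), let $B=[m]\setminus S$. By \eqref{e.product}, the expectation equals the sum of $U(\tau)W_B(\tau)\,q_A(x(\tau),S)$ over the support of $P$. This is at most the expectation of $q_A(x(\tau),S)$ in the run where $B$ tilts. That quantity depends only on the inputs announced by $S$, which are uniform because $S$ is honest. So its expectation is $p$.
\end{proof}

\begin{lemma}\label{l.lower}
$\sigma_t(T)\le4(6m^2)^t\,\opt_t(T)$.
\end{lemma}

\begin{proof}
Let $A$ attain the maximum in \eqref{e.sigma}. Call $\tau$ \emph{typical} if $x=x(\tau)$ satisfies
\[
q_A(x,S)\le p\prod_{i\in S}3mW_i(\tau)\qquad\text{for all }S\subseteq[m].
\]
For $S=\emptyset$ this is an equality. For any other $S$, Lemma \ref{l.tilt}(2) and Markov's inequality show that it fails with $P$-probability at most $(3m)^{-|S|}$. These bounds sum to $(1+\frac1{3m})^m-1<\frac12$, so $\tau$ is typical with probability at least $\frac12$.

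Fix a typical $\tau$. Let $K_i$ be the least element of $\{1,2,4,\dots\}$ that is at least $3mW_i$. Let $B_0$ consist of $t$ players with the largest values of $K_i$, and let $K=\min_{i\in B_0}K_i$. The ratio $K_i/K$ is at least 1 on $B_0$ and at most 1 elsewhere. So for every $S$,
\[
K^{t-|S|}q_A(x,S)\le pK^t\prod_{i\in S}\frac{K_i}K\le pK^t\prod_{i\in B_0}\frac{K_i}K=p\prod_{i\in B_0}K_i.
\]
Since $x\in A$, the right side is at least $\sigma_t(T)$. Each $K_i$ either equals 1 or is less than $6mW_i$. Therefore every typical $\tau$ satisfies
\[
\sigma_t(T)\le\sum_{|B|\le t}(6m)^{|B|}\,p\,W_B(\tau).
\]
Taking expectations under $P$ and applying Lemma \ref{l.tilt}(1) gives
\[
\tfrac12\sigma_t(T)\le\sum_{s=0}^t\binom ms(6m)^s\,\Inf_t(\Pi,T)\le2(6m^2)^t\,\Inf_t(\Pi,T).
\]
As $\Pi$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.exp}]
Group the players into $m/2$ pairs. A \emph{link} for a pair is specified by naming one member the leader and the other the follower, choosing distinct values $a,b$ for the leader, and choosing a set $Y$ of two values for the follower. There are $2\cdot12\cdot6=144$ choices. The link \emph{holds} if the leader has $a$ and the follower's input is in $Y$, or the leader has $b$ and the follower's input is not in $Y$. Each link holds on a quarter of all inputs. By symmetry, each input satisfies a quarter of the links.

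Choose the links of the pairs independently and uniformly, and let $T$ be the set where they all hold. Then $\mu(T)=2^{-m}$. Suppose the pairs announce their inputs one pair at a time, leader first. A pair with $s$ cheaters then satisfies its link with probability at most $2^{s-2}$, whatever came before. Hence $\opt_t(T)\le2^{t-m}$.

Now consider $\Pi$, with $A=T$. The function $Z$ is a product over the pairs, so the weight $W_i$ of a player depends only on the history and on the link of her own pair. Fix a pair, and let $\Gamma\subseteq\Omega$ be the set where its link holds. Averaging $P$ over the other links gives the law $P_\Gamma$ of an honest run conditioned on $x\in\Gamma$. We claim that
\begin{equation}\label{e.excess}
\E_\Gamma\,\E_{P_\Gamma}[\log W_{\mathrm{leader}}]\ge1+\delta.
\end{equation}
Granting this, for some choice of links the set $B$ of leaders of the first $t$ pairs has $\E_P\log W_B\ge(1+\delta)t$. Lemma \ref{l.tilt}(1) and Jensen's inequality then give $\Inf_t(\Pi,T)\ge2^{(1+\delta)t-m}$, as required.

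To prove \eqref{e.excess}, let $Q_\Gamma$ be the law of the run in which the follower tilts toward $\Gamma$ and everyone else is honest, conditioned on the leader's input being $a$ or $b$. On the support of $P_\Gamma$ we have $Q_\Gamma=2U\,W_{\mathrm{follower}}$. So the relative entropy is
\[
\KL(P_\Gamma\,\|\,Q_\Gamma)=\E_{P_\Gamma}[\log W_{\mathrm{leader}}]-1.
\]
Stop at the first history $\pi$ at which one member of the pair has a value of conditional probability greater than $0.3$ under $U$. This rule does not depend on the link, and an honest run always stops. By data processing and the chain rule,
\begin{equation}\label{e.chain}
\KL(P_\Gamma\,\|\,Q_\Gamma)\ge\sum_\pi P_\Gamma(\pi)\,\kappa(\Gamma,\pi).
\end{equation}
Here the sum is over stopping histories, and $\kappa(\Gamma,\pi)\ge0$ is the relative entropy between the two conditional laws of the leader's input given $\pi$.

Fix a stopping history with $U(\pi)>0$. Consider a link whose follower is the player who caused the stop, and whose set $Y$ consists of her two likeliest values. Given $\pi$, the set $Y$ has probability at least $0.3+0.7/3=8/15$, while all four values of the leader have probabilities in $[0.1,0.3]$. It follows that $P_\Gamma(\pi)\ge0.4\,U(\pi)$. Under $Q_\Gamma$ the conditional odds of $a$ against $b$ lie in $[1/3,3]$, and under $P_\Gamma$ they are at least $8/7$ times as large. Thus $\kappa(\Gamma,\pi)\ge\kappa_0$ for an absolute constant $\kappa_0>0$. Averaging \eqref{e.chain} over the 144 choices proves \eqref{e.excess} with $\delta=0.4\,\kappa_0/144$.
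\end{proof}

\section{Even cuts without a referee}

Here we show that one honest participant suffices to make a cut that is nearly even for many sets at once. It is convenient to speak of \emph{seats}. A player may hold several seats, and an honest player uses fresh coins for each move of each seat.

We use two published results.
\begin{itemize}
\item \textbf{A tail bound} \cite{BR}. Let $k\ge4$ be even, and let $X$ be a sum of $k$-wise independent variables with values in $[0,1]$. Then $\Pr[|X-\E X|\ge a]\le8\bigl((k\,\E X+k^2)/a^2\bigr)^{k/2}$ for all $a>0$. In particular, if $M\ge\max\{\E X,k\}$, then
\begin{equation}\label{e.tail}
\Pr\bigl[X\ge M+\sqrt{8kM}\bigr]\le8\cdot2^{-k}.
\end{equation}
\item \textbf{Extractors} \cite{GUV}. There is an integer $C_0\ge1$ such that, for all integers $\ell\ge1$ and $u\ge1+\log\ell$, there is a polynomial-time map $E:\bits^{4\ell}\times\bits^{C_0u}\to\bits^\ell$ with the following property. If $z$ has min-entropy at least $2\ell$, and $y$ is uniform and independent of $z$, then $E(z,y)$ is within statistical distance $2^{-u}$ of uniform. In particular, for each $A\subseteq\bits^\ell$, fewer than $2^{2\ell}$ strings $z$ satisfy $\Pr_y[E(z,y)\in A]>\mu(A)+2^{-u}$.
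\end{itemize}

We begin with a crude selection procedure, which only avoids extremely small sets. Let $D=2C_0+1$.

\begin{lemma}\label{l.avoid}
Let $d\ge0$ and $\ell,b\ge1$ be integers with $4^d\ell\le2^b$. Then $2^d$ seats can select a string in $\bits^\ell$, in time polynomial in $2^d$, $\ell$ and $b$, with the following guarantee. If some seat is honest, then every set $A$ of density at most $2^{-D^db}$ is hit with probability at most $2^{d-b}$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$, the only seat announces a uniform string. For $d\ge1$, put $\lambda=D^{d-1}b$ and $u=\lambda+1$, so that $\lambda+C_0u\le D\lambda$. We may assume $\ell\ge D\lambda$, since otherwise $A$ is empty and any fixed output will do. Split the seats into two halves, and make three recursive selections:
\begin{enumerate}
\item The first half selects $z\in\bits^{4\ell}$.
\item The second half selects $z'\in\bits^\ell$.
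\item The first half selects $y\in\bits^{C_0u}$.
\end{enumerate}
The output is $z'\oplus E(z,y)$. All three lengths are at most $4\ell$, so the induction hypothesis applies. In total there are at most $3^d$ messages, each of length at most $4^d\ell$.

Suppose the second half has an honest seat. Once $z$ is fixed, the output can lie in $A$ only if $z'\in\bigcup_y(A\oplus E(z,y))$. This set has density at most $2^{C_0u-D\lambda}\le2^{-\lambda}$, so it is hit with probability at most $2^{d-1-b}$.

Suppose instead that the first half has an honest seat. Call $z$ bad if $\Pr_y[E(z,y)\in A\oplus z']>2^{-\lambda}$ for some $z'$. Since $\mu(A)+2^{-u}\le2^{-\lambda}$, the bad strings have density at most $2^\ell2^{2\ell}2^{-4\ell}\le2^{-\lambda}$. So $z$ is bad with probability at most $2^{d-1-b}$. If it is not bad, then whatever $z'$ is, step (3) leads into $A$ with probability at most $2^{d-1-b}$.
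\end{proof}

For $1\le r\le j$, a function $h:\bits^{j-r}\to\bits^r$ \emph{cuts} $\bits^j$ into the $2^r$ equal pieces
\[
\bigl\{(y,a\oplus h(y)):y\in\bits^{j-r}\bigr\},\qquad a\in\bits^r.
\]
A union of half of these pieces is again labelled by $\bits^{j-1}$: record $y$ and the rank of the piece. In this way a residual set of size $2^j$ is always identified with $\bits^j$. Labels can be translated in both directions by evaluating the functions $h$ used so far.

\begin{lemma}\label{l.cut}
There is an absolute constant $c\ge1$ with the following property. Let $1\le r\le j\le w$ be integers with $w\ge2$. A group of at most $w$ seats can select a cut of $\bits^j$ into $2^r$ pieces, in time polynomial in $w$, so that the following holds if some seat is honest.

Fix beforehand at most $2^w$ pairs $(g,\theta)$, where $g:\bits^j\to[0,1]$ has average at most $\theta$, and $\theta\ge w^c2^{r-j}$. Then, with probability at least $1-2^{-w}$, each $g$ has average at most $(1+w^{-2})\theta$ on every piece.

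For $r=1$, a uniformly random bisection has the same guarantee.
\end{lemma}

\begin{proof}
Let $d=\lceil\log w\rceil$, and repeat seats until there are $2^d$ of them. Put
\[
b=c_1w,\qquad k=2(D^db+4w),\qquad\ell=kj.
\]
Since $d\le w$, a large enough integer constant $c_1$ ensures $4^d\ell\le2^b$ and $2^{d-b}\le2^{-w}$. Since $k$ is bounded by a polynomial in $w$, we can then fix $c$ so that $w^c\ge8kw^4$.

Read a string of length $\ell$ as a polynomial of degree less than $k$ over $\mathbb F_{2^j}$. Let $h(y)$ be the first $r$ bits of its value at $y$ padded with zeros. For a uniform string, the values of $h$ are uniform and $k$-wise independent. The sum of $g$ over a given piece is then a sum of $k$-wise independent variables in $[0,1]$, with mean at most $M=\theta2^{j-r}$. As $M\ge8kw^4$, we have $\sqrt{8kM}\le M/w^2$. By \eqref{e.tail}, the strings that violate the conclusion have density at most
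\[
2^w\cdot2^r\cdot8\cdot2^{-k}\le2^{-D^db}.
\]
The seats select the string by Lemma \ref{l.avoid}, which proves the first claim.

A uniform bisection can be generated by permuting $\bits^j$ at random and then cutting with a fully random $h$. Conditioned on the permutation, the same estimate bounds the failure probability by $2^{-D^db}\le2^{-w}$.
\end{proof}

\section{Influence under cutting and freezing}

We now prove Theorems \ref{t.main} and \ref{t.formula}. When even cuts are not available, we rely on the following observation, which underlies the analysis of targets in \cite{PPY}.

\begin{lemma}\label{l.ratio}
Suppose a set is divided into $N\ge2$ equal pieces and one is frozen. The density of any target in the unfrozen part is at most $N/(N-1)$ times its previous density. If the frozen piece is uniformly random, the expected density is unchanged.\qed
\end{lemma}

The moment at which even cuts stop being available differs from one part of the target to another. We therefore sort the points of the target by this moment.

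\begin{definition}
A set $A\subseteq\Omega$ is \emph{$(K,\varepsilon)$-spread} if $q_A(x,S)\le\varepsilon K^{|S|-t}$ for all $x\in\Omega$ and $S\subseteq[m]$.
\end{definition}

\begin{lemma}\label{l.peel}
Let $\sigma_t(T)\le\varepsilon\le1$ and $L=\lceil\log(1/\varepsilon)\rceil$. Then $T$ can be partitioned into possibly empty sets $T_0,\dots,T_L$, where $T_a$ is $(2^a,\varepsilon)$-spread.
\end{lemma}

\begin{proof}
Start with $A=T$. While $A$ is nonempty, \eqref{e.sigma} provides $x\in A$ and an integer $a\ge0$ with
\begin{equation}\label{e.light}
q_A(x,S)\le\varepsilon2^{a(|S|-t)}\qquad\text{for all }S.
\end{equation}
If $a>L$, we may replace $a$ by $L$. Indeed, for $|S|\le t$ this does not decrease the right side, and for $|S|>t$ the new right side is at least 1. Move $x$ from $A$ to $T_a$, and repeat.

To see that $T_a$ is spread, fix $S$ and $y\in\Omega$. If no point of $T_a$ agrees with $y$ on $S$, then $q_{T_a}(y,S)=0$. Otherwise, let $x$ be the first such point to be moved. All such points were in $A$ just before that move. Hence $q_{T_a}(y,S)\le q_A(x,S)$, and \eqref{e.light} applies.
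\end{proof}

\begin{lemma}\label{l.spread}
Let $A$ be $(K,\varepsilon)$-spread, with $K\ge1$. In either protocol of Theorem \ref{t.main}, a coalition of at most $t$ players puts the output in $A$ with probability at most $\varepsilon\,(m\log 2K)^{O(t)}$.
\end{lemma}

\begin{proof}
We may assume $A\ne\emptyset$. Taking $S=[m]$ then gives $K^{-m}\le\varepsilon$. Let $j^*$ be the largest integer $j\ge1$ with $2^j<2K(3mj)^c$. Then $j^*=O(\log2K+\log m)$, and hence
\begin{equation}\label{e.jstar}
K\le2^{j^*}\le K\,(m\log2K)^{O(1)}.
\end{equation}

A \emph{box} is a product of $m$ sets, and an \emph{$s$-fiber} of a box is obtained by fixing $s$ of its coordinates. Define the \emph{load} of a box to be the maximum of $K^{-s}|A\cap F|/|F|$ over all $0\le s\le m$ and all $s$-fibers $F$. The load of $\Omega$ is at most $\varepsilon K^{-t}$. The density of $A$ in any box is at most its load.

\emph{Rounds $j>j^*$.} Put $w=3mj$, and consider the box formed by the residual sets. The first $i$ cuts of the round divide it into $2^i$ smaller boxes. Let $\Lambda_i$ be the largest of their loads. We claim that, given everything before the $i$th cut,
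\begin{equation}\label{e.load}
\Lambda_i\le(1+w^{-2})\Lambda_{i-1}\quad\text{with probability at least }1-2^{-w}.
\end{equation}
This is clear if $\Lambda_{i-1}=0$, so suppose otherwise. A fiber of a new box that fixes coordinate $i$ is also a fiber of an old box, and causes no increase. Every other new fiber is one half of an old $s$-fiber $F$ in which coordinate $i$ is free. For such an $F$, and for $y$ in the residual set of player $i$, let
\[
g_F(y)=\frac{\text{density of $A$ in }\{x\in F:x_i=y\}}{\Lambda_{i-1}K^{s+1}}.
\]
By the definition of load, $g_F$ takes values in $[0,1]$ and has average at most $1/K$. There are at most $(2^j+2)^m\le2^{2mj}$ such fibers $F$. Also $1/K\ge w^c2^{1-j}$, because $j>j^*$. Since some player is honest, Lemma \ref{l.cut} with $\theta=1/K$ gives \eqref{e.load}.

The probability that the inequality in \eqref{e.load} ever fails is at most
\[
\sum_{j>j^*}m2^{-3mj}\le2^{-mj^*}\le K^{-m}\le\varepsilon.
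\]
If it never fails, then no matter which halves are frozen, the load grows by a factor of at most $\prod_{j\ge1}(1+(3mj)^{-2})^m<2$. In that case $A$ has density at most $2\varepsilon K^{-t}$ in the residual box at the start of round $\min\{n,j^*\}$.

\emph{The remaining rounds.} Given the history, an honest player's input is uniform on her residual set, because any coins she uses for cutting are independent of her input. So she freezes a uniformly random half of the box. By Lemma \ref{l.ratio}, her turn preserves the expected density of $A$. The coalition has at most $tj^*$ turns, and each at most doubles the density. The final density is the indicator that the output lies in $A$.

Altogether, the output lies in $A$ with probability at most $\varepsilon+2\varepsilon(2^{j^*}/K)^t$. The lemma now follows from \eqref{e.jstar}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.formula}]
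Let $\sigma_t(T)\le\varepsilon\le1$. Apply Lemma \ref{l.spread} to each of the $L+1$ sets of Lemma \ref{l.peel}. A union bound gives
\[
\Inf_t(\Pi,T)\le\varepsilon\Bigl(m\log\frac2\varepsilon\Bigr)^{O(t)}.
\]
The choice $\varepsilon=\sigma_t(T)$, together with Lemma \ref{l.lower}, proves Theorem \ref{t.formula}. Lemma \ref{l.lower} also allows the choice $\varepsilon=\min\{1,4(6m^2)^t\opt_t(T)\}$. Since this is at least $\opt_t(T)$, Theorem \ref{t.main} follows.
\end{proof}

\begin{remark}
If $f$ and $t$ are known, the bisections can be fixed in advance. Partition each $f^{-1}(v)$ as in the proof above. At most $2^{mj}$ of the resulting sets meet the residual box in round $j$, so a cut has to be even for at most $2^{3mj}$ pairs $(g_F,1/K)$. By Lemma \ref{l.cut}, some bisection serves them all. This gives a deterministic protocol with $mn$ bits of communication that satisfies Theorem \ref{t.main} for every value of $f$.
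\end{remark}

\section{Sampling with many players}\label{s.sample}

For the proof of Theorem \ref{t.sample} we can no longer let each cheater double the density of the target, since a single round would cost a factor $2^t$. We instead divide each halving among many turns. Late rounds are played by small committees, which removes the dependence on $m$.

\subsection{Committees}
Let $\alpha=1-t/m$, and let $w_j$ be the least power of two that is at least $j^8$. Begin with a committee whose size is the least power of two that is at least $\max\{m^2,w_n\}$, and deal its seats to the players cyclically.

To pass from $s$ seats to $s/2$, every seat announces a random bit. The seats that announced the less popular bit are kept, with ties going to 0. The first few other seats are added to bring the total to $s/2$. Repeating this produces a committee of each size $w_j$, $j\le n$, which we call committee $j$. It is \emph{good} if its fraction of honest seats is at least $\alpha-7/j^2$.

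\begin{lemma}\label{l.committee}
Let $J$ be the largest index of a committee that is not good, or $0$ if all are good. Then $\E[2^J]=O(1)$ for every strategy of the coalition.
\end{lemma}

\begin{proof}
If the initial size is $s_0$, the initial honest fraction is at least $\alpha-m/s_0\ge\alpha-s_0^{-1/4}$. Consider a committee with $s$ seats, of which $H$ are honest. By Hoeffding's inequality, except with probability $2e^{-\sqrt s/2}$, each bit is announced by at least $(H-s^{3/4})/2$ honest seats. In that case the honest fraction drops by at most $s^{-1/4}$.

If this happens at all sizes above $w_j$, then committee $j$ has honest fraction at least $\alpha-w_j^{-1/4}\sum_{i\ge0}2^{-i/4}\ge\alpha-7/j^2$. Hence $\Pr[J=j]=O(e^{-j^4/2})$ for $j\ge1$, and the lemma follows.
\end{proof}

\subsection{One piece per turn}
Define $r_j$ by $2^{r_j}=2w_j^2$. Let $j_0$ be the largest $j$ with $r_j>j$; this is an absolute constant, and $j_0\ge2$. The protocol first elects all the committees. It then maintains one residual set, initially $\bits^n$. In round $j=n,n-1,\dots,j_0+1$:
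\begin{enumerate}
\item Committee $j$ cuts the residual set into $2w_j^2$ pieces, using Lemma \ref{l.cut} with $r=r_j$ and $w=w_j$.
\item Its seats take turns in cyclic order. Each freezes a uniformly random unfrozen piece, until $w_j^2$ pieces remain. Their union is the new residual set.
\end{enumerate}
Finally, Player 1 picks a uniform element of the residual set, which has at most $2^{j_0}$ elements. The protocol runs in polynomial time. When everyone is honest, Lemma \ref{l.ratio} applied to singletons shows that the output is exactly uniform.

\begin{lemma}\label{l.turns}
If a fraction $\beta$ of the seats of committee $j$ are dishonest, then round $j$ multiplies the expected density of any target by at most $\min\{2,\,2^{\beta+2/w_j}\}$.
\end{lemma}

\begin{proof}
Write $w=w_j$. Give the weight $\log\frac N{N-1}$ to the turn at which $N$ pieces are unfrozen. By Lemma \ref{l.ratio}, it suffices to bound the total weight of the dishonest turns. The weights increase with time, and they telescope to a total of 1.

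The round consists of $w$ cycles through the committee. Every turn weighs less than every turn of the next cycle. So the dishonest turns of any cycle but the last weigh at most $\beta$ times the whole next cycle. The last cycle weighs $\log\frac{w^2+w}{w^2}\le2/w$. The dishonest turns therefore weigh at most $\beta+2/w$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sample}]
If $\alpha\log(1/\mu)\le1$, then $\mu^\alpha\ge\frac12$ and the bound is trivial. Assume otherwise. Let $j^*$ be the largest $j$ with $\mu2^j<w_j^c2^{r_j}$. Then $j^*\ge j_0$ and $j^*=O(\log(2/\mu))$, and
\[
2^7/\mu\le2^{j^*}\le\mu^{-1}\bigl(2\log(2/\mu)\bigr)^{O(1)}.
\]
Condition on the election of the committees. We claim that the output lies in $T$ with conditional probability
\begin{equation}\label{e.sample}
O\bigl(2^J\mu\,2^{j^*t/m}\bigr).
\end{equation}
If $J>j^*$, then $2^J\mu\ge1$ and there is nothing to prove. So suppose $J\le j^*$.

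For $j>j^*$, committee $j$ is good. It has an honest seat, since $7/j^2<1/j<1/\log(1/\mu)<\alpha$. Apply Lemma \ref{l.cut} to the indicator of $T$, with $\theta$ the larger of $\mu$ and the current density of $T$. Except with probability $\sum_{j>j^*}2^{-w_j}\le2^{-j^*}\le\mu$, the density after these rounds is at most $\mu\prod_{j>j^*}(1+w_j^{-2})\le2\mu$, whichever pieces are frozen.

For the later rounds we use Lemma \ref{l.turns}. A round with $J<j\le j^*$ multiplies the expected density by at most $2^{t/m+9/j^2}$. A round with $j\le J$ multiplies it by at most 2, and the final choice by at most $2^{j_0}$. Since $\sum_j j^{-2}$ converges, this proves \eqref{e.sample}. The theorem follows from Lemma \ref{l.committee} and the upper bound on $2^{j^*}$.
\end{proof}

\section{Limitations and further questions}

Theorem \ref{t.main} gives any fixed number of players the kind of guarantee that was known for two. Three restrictions remain.

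\begin{itemize}
\item \textbf{The size of the loss.} A generic protocol must sometimes lose a factor $2^{\Omega(t)}$, and ours loses $(m\log(2/\opt_t))^{O(t)}$. We have not determined the correct base. Nor do we know whether the logarithmic factor in Theorem \ref{t.sample} is needed.

\item \textbf{Large coalitions and likely targets.} Theorems \ref{t.main} and \ref{t.formula} say little when $t\log m$ is comparable to $\log(1/\opt_t)$ or larger. By Theorem \ref{t.exp}, a nearly optimal protocol in this range must in general depend on the function. It would be interesting to find a parameter that replaces $\sigma_t$ there.

\item \textbf{Independent inputs.} Uniformity is a mild assumption, since the bounds do not depend on $n$: a player whose input has dyadic probabilities can encode it as a uniform string. Independence is used throughout, and we have no result for correlated inputs.
\end{itemize}

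We have also made no attempt to save rounds. The protocols of \cite{SV,GVZ} are much faster than ours, and we do not know how many rounds are needed to attain the optimal exponent for all targets at once.

\end{document}
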